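\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\gb}{\beta}
\newcommand{\gep}{\varepsilon}
\newcommand{\gp}{\varphi}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\br}[1]{\langle #1\rangle}

\title[Disorder irrelevance for correlated percolation]{Disorder irrelevance for percolation in a long-range correlated environment above six dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the Harris criterion, in the form given by Weinrib and Halperin, for spread-out percolation in a Gaussian environment in dimension $d\ge7$. If the covariance is $O(|x|^{-a})$ with $a>4$, weak disorder preserves the mean-field exponents of the susceptibility and of the critical cluster size. If it is of order $|x|^{-a}$ with $a<4$, mean-field behavior fails at every disorder strength. The first case includes the Gaussian free field environment in every dimension $d\ge7$, for which the percolation probability is shown to vanish at the threshold.
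\\
2020 \textit{Mathematics Subject Classification: 82B44, 82B43, 60K35, 60K37}\\
\textit{Keywords: Disordered Models, Harris Criterion, Correlated Percolation, Mean-Field Exponents, Gaussian Free Field}
\end{abstract}

\section{Introduction and presentation of the results}

The Harris criterion \cite{Harris} predicts whether weak quenched disorder changes the critical exponents of a system. It compares the average of the disorder over a box of side $r$ with the width $r^{-1/\nu}$ of the critical window of that box, $\nu$ being the correlation length exponent of the pure system. If the covariance of the disorder decays like $|x|^{-a}$ with $a<d$, this average is of order $r^{-a/2}$. Weinrib and Halperin \cite{WH} concluded that disorder should be irrelevant for $a\nu>2$ and relevant for $a\nu<2$.

Pinning models have been the main mathematical testing ground for these predictions. For independent disorder, irrelevance was proved by Alexander \cite{Alexander} and Toninelli \cite{Toninelli}. Lacoin \cite{Lacoin} then derived it, by a martingale argument, from the finiteness of the mean overlap $\sum_n\bP(n\in\tau)^2$ of two copies of the underlying renewal. For correlated disorder see \cite{Berger,SWW}. The proofs of irrelevance in \cite{Alexander,Toninelli,Lacoin} rely on a special circumstance: the critical point equals its annealed value, which is explicit, so one knows where to compute.

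In this paper we prove irrelevance for a non-directed model with power-law correlations, where no such identification of the critical point is available. The model is percolation above six dimensions. There $\nu=1/2$, and the predicted threshold is $a=4$ \cite{Weinrib}.

\medskip

Let $d\ge7$. We write $|x|$ for the Euclidean norm, $\Lambda_r=[-r,r]^d\cap\Z^d$, and $J$ for the uniform probability on $\Lambda_L\setminus\{0\}$. A function on $\Z^d$ is \emph{symmetric} if it is invariant under permutations and sign changes of the coordinates. The environment is a centered stationary Gaussian field $(\gp_x)_{x\in\Z^d}$, with law $\bbP$, whose covariance $\kappa(x)=\bbE[\gp_0\gp_x]$ is symmetric and satisfies
\begin{equation}\label{cov}
|\kappa(x)|\le(1+|x|)^{-a}.
\end{equation}
Fix a disorder strength $\sigma\in[0,1]$ and set
\[
J^\gp(x,y):=J(x-y)\,e^{\sigma(\gp_x+\gp_y)}.
\]
Given $\gp$ and $\gb\ge0$, the edges $\{x,y\}$ are declared open independently, with probability $1-\exp(-\gb J^\gp(x,y))$. We call $\bP^\gp_\gb$ the resulting law and $\bP_\gb:=\bbE\,\bP_\gb^\gp$ its average, which is a dependent percolation model. Let $\cC$ be the cluster of the origin and
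\[
G_\gb(x,y):=\bP^\gp_\gb(x\lra y),\qquad g_\gb(x):=\bbE\,G_\gb(0,x).
\]
The susceptibility, the percolation probability and the critical point are
\[
\chi(\gb):=\sum_xg_\gb(x),\qquad\theta(\gb):=\bP_\gb(|\cC|=\infty),\qquad\gb_c:=\sup\{\gb:\chi(\gb)<\infty\}.
\]
Connection probabilities need not decay exponentially when the correlations are long-ranged. We therefore define the correlation length as
\[
\ell(\gb):=\sup\{r\ge1:\ \bP_\gb(0\lra\Lambda_r^c)\ge r^{-3d}\}.
\]

For $\sigma=0$ and large $L$, mean-field behavior was established by Hara and Slade \cite{HS}, through the triangle condition of \cite{AN,BA}. Other proofs have appeared recently \cite{DMPS,BR}. All of them use the BK inequality or the independence of edges, and neither is available under $\bP_\gb$. For the metric graph Gaussian free field, critical exponents have been obtained with the help of exact formulas \cite{DPR,CD}. Apart from such integrable cases, we know of no proof of mean-field behavior for percolation with non-summable correlations. Our main result provides one in the whole range $a>4$.

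\begin{theorem}\label{main}
Let $d\ge7$, $a>4$ and $\gep\in(0,1)$. There is $L_0$ such that for every $L\ge L_0$ there is $\sigma_0>0$ with the following property. If $\sigma\le\sigma_0$ and \eqref{cov} holds, then $0<\gb_c<\infty$ and there are constants $c,C>0$ such that:
\begin{itemize}
\item[(i)] for all $\gb<\gb_c$,
\[
\frac{1-\gep}{\gb_c-\gb}\le\chi(\gb)\le\frac{1+\gep}{\gb_c-\gb};
\]
\item[(ii)] for all $n\ge1$ and $\gb\ge\gb_c$,
\[
cn^{-1/2}\le\bP_{\gb_c}(|\cC|\ge n)\le Cn^{-1/2},\qquad\theta(\gb)\le C(\gb-\gb_c);
\]
\item[(iii)] for all $\gb<\gb_c$ close enough to $\gb_c$,
\[
(\gb_c-\gb)^{-1/2+\gep}\le\ell(\gb)\le(\gb_c-\gb)^{-1/2-\gep};
\]
\item[(iv)] for all $x\neq0$ and $t\ge1$,
\[
\bbP\big(G_{\gb_c}(0,x)>t|x|^{-(d-2-\gep)}\big)\le Ce^{-t^c}.
\]
\end{itemize}
\end{theorem}

To identify $\gb_c$ with the percolation threshold we use a mild structural assumption.

\medskip\noindent
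(D) \emph{There are $c,C>0$ such that, for every $R\ge1$, the field $\gp$ has the law of a sum $\gp^R+\psi^R$ of two independent centered Gaussian fields of the following kind. We have $\mathrm{Var}(\psi^R_x)\le CR^{-c}$, and $\gp^R_x$ is a linear function of $(W_z)_{z\in x+\Lambda_R}$, where the $W_z$ are independent finite-dimensional standard Gaussian vectors.}

\begin{proposition}\label{sharp}
Under {\rm(D)}, $\theta(\gb)>0$ for every $\gb>\gb_c$.
\end{proposition}

The Gaussian free field satisfies \eqref{cov} with $a=d-2$, up to a constant that can be absorbed in $\sigma$. It also satisfies (D), by a decomposition of the type used in \cite{DGRS}. Indeed, the transition operator of the lazy simple random walk is $P=BB^*$, where $BW(x)=(4d)^{-1/2}\sum_{e\ni x}W_e$ is a sum over nearest-neighbor edges. For independent white noises $W_n,W_n'$, the field $\sum_{n\ge0}(P^nW_n+P^nBW_n')$ has covariance $\sum_nP^n$, and one can split the sum at $n=R$. So for this environment, in every dimension $d\ge7$, the percolation probability vanishes at the percolation threshold.

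For any $a>0$, the field $\sum_{k\ge0}2^{-k(a+d)/2}\sum_{z\in x+\Lambda_{2^k}}W_k(z)$ satisfies (D) and has covariance of order $(1+|x|)^{-a}$. The next statement shows that the condition $a>4$ cannot be relaxed to any $a<4$: for such fields, (i) and (iii) are incompatible when $\gep<2/a-1/2$. It is an instance of the finite-size scaling argument of Chayes, Chayes, Fisher and Spencer \cite{CCFS}.

\begin{proposition}\label{converse}
Assume \eqref{cov} with $0<a<4$, and $\kappa(x)\ge c(1+|x|)^{-a}$ for some $c>0$. Let $L\ge1$ and $\sigma>0$. If $\chi(\gb_0)=\infty$, then $\limsup_{\gb\uparrow\gb_0}(\gb_0-\gb)^{2/a}\ell(\gb)>0$.
\end{proposition}

\begin{proof}
Let $A_r=\{0\lra\Lambda_r^c\}$. As $\chi(\gb_0)=\infty$, we have $\bP_{\gb_0}(A_r)\ge r^{-d-1}$ for infinitely many $r$. For a suitable $C$, the function $f=Cr^{a/2-d}\,\kappa*\ind_{\Lambda_{r+L}}$ is at least $r^{-a/2}$ on $\Lambda_{r+L}$, and its Cameron--Martin norm is bounded uniformly in $r$. Set $\gb=\gb_0\exp(-2\sigma r^{-a/2})$. By monotonicity, the Cameron--Martin formula and the Cauchy--Schwarz inequality,
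\[
\bP_{\gb_0}(A_r)\le\bbE\,\bP^{\gp+f}_\gb(A_r)\le C'\,\bP_\gb(A_r)^{1/2}.
\]
Hence $\ell(\gb)\ge r$ for infinitely many $r$, while $\gb_0-\gb$ is of order $r^{-a/2}$.
\end{proof}

\begin{rem}\rm
The exponents in (i) and the cluster size exponent in (ii) are exact. Those in (iii) and (iv) are obtained up to $\gep$, as in \cite{DMPS} for the pure model. We do not prove a linear lower bound on $\theta$, and we do not treat the marginal case $a=4$.
\end{rem}

We now present the three propositions behind Theorem \ref{main}. We may assume $a\le5$, and we fix
\[
\eta:=\min(\gep,a-4)/10,\qquad b:=\lceil10d/\gep\rceil.
\]
We write $\|\cdot\|_p$ for the norm of $L^p(\bbP)$ and $|\cdot|_q$ for that of $\ell^q(\Z^d)$. A positive function $h$ on $\Z^d$ is called \emph{$D$-regular} if $h(0)\ge1$, $h(x)\le D(1+|x|)^{-(d-2-\eta)}$, and
\[
h(x)\le h(y)\le D\Big(\frac{1+|x|}{1+|y|}\Big)^bh(x)\qquad\text{whenever }|y|\le|x|.
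\]
One of $|u-z|$ and $|z-v|$ is always at least $|u-v|/2$, so such a function satisfies
\begin{equation}\label{3G}
h(u-z)h(z-v)\le2^bD\,h(u-v)\,[h(u-z)+h(z-v)].
\end{equation}

The role of the overlap of \cite{Lacoin} is played here by $\sum_{z,z'}|\kappa(z-z')|h(z)h(z')$, which is finite because $a>4$. But a second moment computation does not close. The variation of $G$ with the environment is quadratic in $G$, so a bound on fluctuations in $L^p$ requires moments of higher order. The obstruction is real, since the environment contains arbitrarily large supercritical regions. Our first proposition, which is the main new ingredient, shows that one sufficiently high moment controls all the others.

\begin{proposition}\label{tails}
There is $p=p(d,\eta,b)\ge6$ with the following property. Let $\gb\le2$, and let $h$ be a $D$-regular function such that $\|G_\gb(0,x)\|_p\le h(x)$ for all $x$. Then, for all $x$ and $t\ge1$,
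\begin{align}
\bbP\big(G_\gb(0,x)>t\,h(x)\big)&\le Ce^{-t^c},\label{tail}\\
\|G_\gb(0,x)-g_\gb(x)\|_p&\le C\sigma h(x),\label{fluct}
\end{align}
where $c,C>0$ depend only on $d,\eta,b,L,D$.
\end{proposition}

The second proposition is deterministic. Following \cite{DMPS}, set
\[
F_\gb:=J*g_\gb,\qquad\xi(\gb)^2:=\frac1{\chi(\gb)}\sum_x|x|^2F_\gb(x)=\xi(0)^2+\frac1{\chi(\gb)}\sum_x|x|^2g_\gb(x).
\]
Note that $\xi(\gb)\ge\xi(0)\ge L$. With $\br x:=L+|x|$, define
\[
\Phi_\xi(x):=\xi^{-d}\min\big\{(\xi/\br x)^{d-2+\eta},(\xi/\br x)^b\big\},\qquad\Psi(x):=L^{-d}(L/\br x)^{d-2-\eta},
\]
and $H_\gb:=\min\{\chi(\gb)\Phi_{\xi(\gb)},\Psi\}$. We often omit $\gb$ from the notation.

\begin{proposition}\label{flow}
There is $C_*=C_*(d,\eta,b)\ge1$ such that for every $K\ge1$ there are $L_1,\lambda_1>0$ with the following property. Let $L\ge L_1$ and $\lambda\le\lambda_1$. Let $(g_\gb)_{0\le\gb\le\gb_1}$ be non-negative symmetric functions with $g_0=\ind_0$ and $g_\gb(0)=1$, Lipschitz in $\gb$, and decaying exponentially in $x$ uniformly in $\gb$. Assume that on $[0,\gb_1]$
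\begin{equation}\label{flowhyp}
F\le K\chi\Phi_\xi,\qquad|\partial_\gb F-F*F|\le\lambda\chi^2\,\Phi_\xi*\Phi_\xi\quad\text{a.e.}
\end{equation}
Then $F\le C_*H$ on $[0,\gb_1]$, and
\begin{equation}\label{chixi}
|\partial_\gb\chi^{-1}+1|\le C_*\lambda\quad\text{a.e.},\qquad\chi^{1-C_*\lambda}\le\xi^2/\xi(0)^2\le\chi^{1+C_*\lambda}.
\end{equation}
\end{proposition}

The point is that $C_*$ does not depend on $K$. The comparison with a random walk that underlies this statement comes from Duminil-Copin, Markar, Panis and Slade \cite{DMPS}. Their theorem assumes an exact finite-difference inequality that we do not have for $g_\gb$, so we give a proof that tolerates errors of both signs. The two propositions feed each other, and a continuity argument gives the third.

\begin{proposition}\label{boot}
There are $K,L_0$, and $\sigma_0>0$ for each $L\ge L_0$, such that if $\sigma\le\sigma_0$, then $0<\gb_c<2$ and for all $\gb<\gb_c$
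\begin{gather}
\|G_\gb(0,x)\|_p\le\ind_0(x)+KH_\gb(x),\label{envelope}\\
|(\gb_c-\gb)\chi-1|\le\gep,\qquad\chi^{1-\gep/2}\le\xi^2/\xi(0)^2\le\chi^{1+\gep/2}.\label{exponents}
\end{gather}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Item (i) is part of \eqref{exponents}. The function $G_{\gb_c}$ is the increasing limit of $G_\gb$ as $\gb\uparrow\gb_c$, because each $G_\gb$ is a supremum of finite-volume probabilities. So (iv) follows from \eqref{envelope} and \eqref{tail}, with $h$ a large multiple of $(1+|x|)^{-(d-2-\eta)}$.

For (iii), let $\Delta=\gb_c-\gb$ be small, so that $c\Delta^{-1/2+\gep/4}\le\xi\le C\Delta^{-1/2-\gep/4}$. If $r\ge\Delta^{-1/2-\gep}$, then $\xi/r\le Cr^{-\gep/2}$ and $\chi\le2r^2$. By \eqref{envelope},
\[
\bP_\gb(0\lra\Lambda_r^c)\le\sum_{|x|>r}g_\gb(x)\le C\chi\,(\xi/r)^{b-d}\le Cr^{-3d-1},
\]
which gives the upper bound. Next, $\sum_{|x|\ge\xi/2}|x|^2g_\gb(x)\ge\chi\xi^2/2$, which diverges as $\Delta\to0$. Hence $g_\gb(x)\ge|x|^{-d-3}$ for some $x$ with $|x|\ge\xi/2$, which gives the lower bound.

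For (ii) we use the relative entropy method of \cite{DM,Hutchcroft}, at fixed $\gp$. Let $\gb_c/2\le\gb'<\gb_c$ and $\gb=(1+t)\gb'$ with $t>0$. Explore $\cC$ edge by edge, until it is complete or $n$ vertices have been found. Write $w=\gb'J^\gp(u,v)$. The relative entropy of the state of $\{u,v\}$ at $\gb'$ with respect to its state at $\gb$ is at most that of two Poisson laws with means $w$ and $(1+t)w$, hence at most $t^2w$. By the chain rule, the relative entropy of the whole exploration is at most $t^2\gb'\sum_{u,v}G_{\gb'}(0,u)J^\gp(u,v)$. It also dominates the squared Hellinger distance, and thus the squared difference of the square roots of the two probabilities of $\{|\cC|\ge n\}$. Averaging over $\gp$, and using $\sum_x\|G_{\gb'}(0,x)\|_p\le C\chi(\gb')$, we get
\[
\bP_\gb(|\cC|\ge n)\le2\chi(\gb')/n+Ct^2\chi(\gb').
\]
The choice $\gb=\gb_c$, $\gb'=\gb_c(1-n^{-1/2}/2)$ gives $\bP_{\gb_c}(|\cC|\ge n)\le Cn^{-1/2}$. For $\gb\in(\gb_c,3\gb_c/2]$, the choice $\gb'=2\gb_c-\gb$ and $n\to\infty$ gives the bound on $\theta$, which is trivial for larger $\gb$.

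The first bound implies $\bE_\gb[|\cC|\ind_{|\cC|<n}]\le C'\sqrt n$ for $\gb\le\gb_c$, with $C'\ge1$. Choose $\gb<\gb_c$ with $\chi(\gb)=2C'\sqrt n$. The tree-graph inequality \cite{AN} and \eqref{envelope} give
\[
\bE_\gb|\cC|^2\le\sum_{x,y,z}\bbE[G_\gb(0,z)G_\gb(z,x)G_\gb(z,y)]\le C\chi^3.
\]
By Cauchy--Schwarz, $\bP_{\gb_c}(|\cC|\ge n)\ge(\chi/2)^2/(C\chi^3)\ge cn^{-1/2}$.
\end{proof}

\section{Proofs}

For fixed $\gp$ the edges are independent, so the BK inequality applies. We think of $G$ and $J^\gp$ as matrices. We write $G^\Lambda$ for the probability of a connection inside $\Lambda$, and $G(A,A')=\sum_{u\in A,v\in A'}G(u,v)$.

We first recall some classical estimates \cite{AN}. In a finite set $\Lambda$, Russo's formula shows that the derivative of $G^\Lambda(x,y)$ with respect to the rate $\gb J^\gp(u,v)$ is $\pi(u,v)+\pi(v,u)$, where
\[
\pi(u,v):=\bE^\gp_\gb\big[\ind_{\{x\lra u\text{ in }\Lambda\}}\,G^{\Lambda\setminus\cC_x}(v,y)\big]
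\]
and $\cC_x$ is the cluster of $x$ in $\Lambda$. By BK, $0\le G^\Lambda(v,y)-G^{\Lambda\setminus A}(v,y)\le\sum_{z'\in A}G(v,z')G(z',y)$. Together with the tree-graph inequality for $\{x\lra u,\,x\lra z'\}$, this gives
\begin{equation}\label{russo}
0\le G^\Lambda(x,u)G^\Lambda(v,y)-\pi(u,v)\le\sum_{z,z'}G(x,z)G(z,u)G(z,z')G(v,z')G(z',y).
\end{equation}

\subsection{Proof of Proposition \ref{tails}}

Constants in this subsection depend only on $d,\eta,b,L,D$. Set
\[
s=\frac d{2+2\eta},\qquad q=\frac d{2+3\eta/2},
\]
so that $2<s<q$, and let $s',q'$ be the conjugate exponents. Regularity gives $|h|_{s'}\le|h|_{q'}\le C$. As $a\ge4+10\eta$, we have $|\kappa|_{s/2}\le C$, and Young's inequality yields
\begin{equation}\label{young}
\sum_{z,z'}|\kappa(z-z')\,m(z)\,m(z')|\le C|m|_{s'}^2
\end{equation}
for every function $m$. This is the only use of the condition $a>4$.

Let $\mathbb B$ be the unit ball of the Cameron--Martin space of $\gp$. Every $f\in\mathbb B$ satisfies $|\sum_zm(z)f_z|^2\le\mathrm{Var}(\sum_zm(z)\gp_z)$ for finitely supported $m$. Hence $|f|_s\le C$, by \eqref{young} and duality. We use Borell's isoperimetric inequality \cite{Borell}: if $\bbP(\mathcal A)\ge1/2$, then $\gp\in\mathcal A+t\mathbb B$ outside an event of probability $e^{-t^2/2}$.

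Choose $\vartheta>0$ so that $\mu:=3s\vartheta$ satisfies $\mu(b+2)\le1/8$. Then choose $\zeta\in(0,\vartheta)$ with $5q\zeta<\vartheta(q-s)$, and set $p=\max(6,(d+1)/\zeta)$. Fix $x$, let $R$ be large, and define
\[
\rho(z):=R+\min(|z|,|z-x|),\qquad\Gamma(u,v):=\rho(u)^\zeta\rho(v)^\zeta h(u-v).
\]
Let $\mathcal A$ be the set of environments such that $G(u,v)\le\Gamma(u,v)$ and $e^{\sigma\gp_u}\le\rho(u)^\zeta$ for all $u,v$. Since $\sum_u\rho(u)^{-\zeta p}\le C/R$, Markov's inequality gives $\bbP(\mathcal A)\ge1/2$. We shall prove the following deterministic statement, for all $R$ larger than a constant:
\begin{equation}\label{claim}
\gp=\gp'+f,\quad\gp'\in\mathcal A,\quad|f|_s\le CR^\zeta\qquad\Longrightarrow\qquad G(0,x)\le R^{b+1}h(x).
\end{equation}
Borell's inequality with $t=R^\zeta$ then gives \eqref{tail}.

To prove \eqref{claim}, we treat the small values of $f$ as a perturbation. Where $f$ is large, we only use that probabilities are at most one. Let
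\[
B:=\{z:|f_z|>\rho(z)^{-\vartheta}\}\cup\{0,x\}.
\]
This set is sparse: for $r\ge R$,
\begin{equation}\label{sparse}
\#\{z\in B:\rho(z)\le r\}\le2+|f|_s^s\,r^{s\vartheta}\le r^\mu.
\end{equation}

\medskip\noindent\emph{Step 1: connections that avoid $B$.}
Let $G'$ be the connection probability in the environment $\gp'$. Let $G''$ be the probability, in the environment $\gp$, of a connection by a path with no vertex in $B$. Set $\Delta(u,v)=\gb(J^\gp-J^{\gp'})_+(u,v)\ind_{u,v\notin B}$. As $|f|\le1$ outside $B$,
\[
\Delta(u,v)\le C\rho(u)^\zeta\rho(v)^\zeta(|f_u|+|f_v|)J(u-v)\ind_{u,v\notin B}.
\]
Outside $B$, the percolation in $\gp$ is dominated by the union of the percolation in $\gp'$ and an independent one with rates $\Delta$. Cutting a self-avoiding path at the edges of the second kind and applying BK, we obtain $G''\le\sum_{n\ge0}G'(\Delta G')^n$.

Both $h$ and $\rho$ change by a bounded factor when their argument moves by a vector of $\Lambda_L$. So, with $V=\rho^{4\zeta}|f|\ind_{B^c}$, \eqref{3G} and H\"older's inequality give
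\[
\Gamma\Delta\Gamma(u,v)\le C\rho(u)^\zeta\rho(v)^\zeta\sum_zh(u-z)V(z)h(z-v)\le C|V|_q\,\Gamma(u,v).
\]
Moreover,
\[
|V|_q^q\le|f|_s^s\,\sup_z\rho(z)^{4\zeta q-\vartheta(q-s)}\le CR^{5\zeta q-\vartheta(q-s)},
\]
which tends to zero as $R\to\infty$. Thus $\Gamma\Delta\Gamma\le\Gamma/2$, and $G''\le2\Gamma$.

\medskip\noindent\emph{Step 2: grouping the points of $B$.}
Link two points $z,z'\in B$ if $|z-z'|\le\rho(z)^{1/2}+\rho(z')^{1/2}$, and let $(B_i)$ be the connected components. Let $z_i$ be a point minimizing $\rho$ on $B_i$, and put $r_i=\rho(z_i)$.

Since $\rho$ is $1$-Lipschitz, a link starting in $\{\rho\le2r_i\}$ has length at most $Cr_i^{1/2}$. By \eqref{sparse}, a self-avoiding chain of links from $z_i$ has at most $(2r_i)^\mu$ links up to its first exit from that set. It therefore moves by at most $Cr_i^{1/2+\mu}<r_i$, and never exits. We conclude that
\[
|B_i|\le(2r_i)^\mu,\qquad\max_{z\in B_i}|z-z_i|\le Cr_i^{1/2+\mu}.
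\]
Let $N_i=B_i+\Lambda_L$. If $i\ne j$, $u\in N_i$ and $v\in N_j$, then $|u-v|\ge(r_i^{1/2}+r_j^{1/2})/2$. Hence $|z_i-z_j|\le C(r_ir_j)^\mu|u-v|$. Step 1 and the regularity of $h$ now give
\begin{equation}\label{blocks}
G''(N_i,N_j)\le C(r_ir_j)^{\mu b+\mu+\zeta}h(z_i-z_j)\le C(r_ir_j)^{1/8}h(z_i-z_j).
\end{equation}
Using $|z_i-z_j|\ge r_i^{1/2}$ and \eqref{sparse}, we also have, for every $j$,
\[
\sum_{i\ne j}r_i^{1/4}h(z_i-z_j)\le C\sum_ir_i^{-2}\le C/R.
\]
By \eqref{3G}, it follows that for $j\ne k$
\begin{equation}\label{contract}
\sum_{i\ne j,k}h(z_j-z_i)\,r_i^{1/4}\,h(z_i-z_k)\le\frac CR\,h(z_j-z_k).
\end{equation}

\medskip\noindent\emph{Step 3: summing over the components.}
If $0$ and $x$ lie in the same component, then $|x|\le R$. In that case $G(0,x)\le1\le D(1+R)^bh(x)$, and \eqref{claim} holds. Otherwise, say $0\in B_1$ and $x\in B_2$; we may take $z_1=0$ and $z_2=x$.

Follow an open self-avoiding path from $0$ to $x$, from its last visit to $B_1$ until its next visit to $B$, which occurs in some $B_{i_1}$. If $i_1\ne2$, start again from the last visit to $B_{i_1}$, and continue until $B_2$ is reached. This produces distinct components, whose neighborhoods $N_i$ are joined by disjoint open paths avoiding $B$. By BK,
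\[
G(0,x)\le\sum_{n\ge0}\ \sum_{\substack{i_1,\dots,i_n\notin\{1,2\}\\ \text{distinct}}}G''(N_1,N_{i_1})\,G''(N_{i_1},N_{i_2})\cdots G''(N_{i_n},N_2).
\]
Insert \eqref{blocks}, and sum successively over $i_1,\dots,i_n$ using \eqref{contract}. The result is
\[
G(0,x)\le CR^{1/4}h(x)\sum_{n\ge0}(C/R)^n,
\]
which proves \eqref{claim} and hence \eqref{tail}.

\medskip\noindent\emph{Step 4: fluctuations.}
Let $\Lambda$ be finite, $X=G^\Lambda(0,x)$ and $\partial_z=\partial/\partial\gp_z$. By \eqref{russo},
\[
0\le\partial_zX\le\sigma\gb\sum_vJ^\gp(z,v)\,[G(0,z)G(v,x)+G(0,v)G(z,x)].
\]
The bound \eqref{tail} gives $\|G(u,v)\|_{3p}\le Ch(u-v)$. By H\"older's inequality and \eqref{3G},
\[
\|\partial_zX\|_p\le C\sigma\,h(x)\,[h(z)+h(x-z)].
\]
The Gaussian Poincar\'e inequality in $L^p$ \cite{Pisier} states that
\[
\|X-\bbE X\|_p^2\le C\Big\|\sum_{z,z'}\kappa(z-z')\,\partial_zX\,\partial_{z'}X\Big\|_{p/2}.
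\]
By \eqref{young}, the right-hand side is at most $C\sigma^2h(x)^2$. Letting $\Lambda\uparrow\Z^d$ gives \eqref{fluct}. \qed

\subsection{Proof of Proposition \ref{flow}}

Here $C$ and $O(\cdot)$ depend only on $d,\eta,b$, and any further dependence is shown by subscripts. For $\xi\ge L$ we have $\sum_x|x|^j\Phi_\xi(x)\le C\xi^j$ for $0\le j\le4$. Splitting a convolution according to which argument is the larger gives
\begin{equation}\label{conv}
\Phi_\xi*\Phi_\xi(x)\le C\xi^{-d}\min\big\{(\xi/\br x)^{d-4+2\eta},(\xi/\br x)^b\big\}\le C\Phi_\xi(x).
\end{equation}
We begin by showing that a long geometric sum forgets the constant in the bound on its steps.

\begin{lemma}\label{geom}
Let $K\ge1$ and let $L$ be large, depending on $K$. Let $P=J*P_0$, where $P_0$ is a symmetric probability. Set $\xi^2=\sum_x|x|^2P(x)$ and assume $P\le K\Phi_\xi$. Then for every $A\ge1$,
\[
Q_A:=\frac1A\sum_{k\ge1}\Big(1-\frac1A\Big)^{k-1}P^{*k}\le\big(C+C_KA^{-\eta/2}\big)\Phi_{\xi\sqrt A}.
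\]
\end{lemma}

\begin{proof}
We first prove that there is $k_0=k_0(K)$ such that
\begin{equation}\label{llt}
\sup_xP^{*k}(x)\le C(\xi^2k)^{-d/2}\qquad\text{for }k\ge k_0.
\end{equation}
The Fourier transform $\hat P(t)$, $t\in[-\pi,\pi]^d$, is real and $\xi$-Lipschitz. Since $\sum_x|x|^4P(x)\le C_K\xi^4$, there is $c_K\in(0,1/4]$ such that
\[
0\le\hat P(t)\le e^{-\xi^2|t|^2/(4d)}\qquad\text{for }|t|\le c_K/\xi.
\]
Also $|\Phi_\xi|_{d/(d-1)}\le C/\xi$, so the Hausdorff--Young inequality gives
\begin{equation}\label{HY}
\int|\hat P(t)|^d\,dt\le C_K\xi^{-d}.
\end{equation}
We claim that $|\hat P(t)|\le1-1/(16n^2)$ for $|t|\ge c_K/\xi$, if $n=n(K)$ is large enough. For $|t|\ge\pi/(2n)$ this follows from $|\hat P|\le|\hat J|\le1/2$, valid for large $L$. Suppose it fails at some $t$ with $c_K/\xi\le|t|<\pi/(2n)$. The elementary inequality $1-\hat P(2jt)\le4j^2(1-|\hat P(t)|)$ shows that $\hat P(2jt)\ge3/4$ for $1\le j\le n$. Then $\hat P\ge1/2$ on $n$ disjoint balls of radius $c_K/\xi$ in the torus, which contradicts \eqref{HY} for large $n$. The claim and \eqref{HY} give
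\[
\int|\hat P|^k\le C(\xi^2k)^{-d/2}+C_K\xi^{-d}\big(1-1/(16n^2)\big)^{k-d},
\]
and \eqref{llt} follows.

Now write $r=\br x/\xi$. We show that for $k\ge2k_0$,
\begin{equation}\label{offdiag}
P^{*k}(x)\le C(\xi^2k)^{-d/2}(1+r^2/k)^{-b/2}+C_K\,k\,\ind_{k\le r^2}\Phi_\xi(x).
\end{equation}
For $r^2\le4k$ this is \eqref{llt}. Otherwise $|x|\ge\br x/2$, and we put $y=|x|/(b\sqrt d)$. Walks from $0$ to $x$ with a step longer than $y$ contribute at most $k\sup_{|z|>y}P(z)\le C_Kk\Phi_\xi(x)$.

Cut the remaining walks into two halves. One half moves by at least $u=|x|/(2\sqrt d)$ in some coordinate. Bennett's inequality says that a sum of independent centered variables bounded by $y$, with total variance at most $v$, exceeds $u$ with probability at most $(ev/(uy))^{u/y}$. Apply it to the truncated steps, with $v=k\xi^2$ and $u/y=b/2$: the probability is at most $C(k/r^2)^{b/2}$. The displacement of the other half is then prescribed, and \eqref{llt} applies to it. This proves \eqref{offdiag}. For $k<2k_0$, \eqref{conv} gives $P^{*k}\le C_K\Phi_\xi$.

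It remains to sum over $k$, with weights at most $eA^{-1}e^{-k/A}$. The first term of \eqref{offdiag} contributes at most $CA^{-1}\xi^{-d}r^{2-d}$ if $r\le\sqrt A$, and at most $CA^{(b-d)/2}\xi^{-d}r^{-b}$ if $r\ge\sqrt A$. In both cases this is at most $C\Phi_{\xi\sqrt A}(x)$. All the other terms contribute at most
\[
C_KA^{-1}\big(1+\min(r^4,A^2)\big)\Phi_\xi(x).
\]
For $r\le\sqrt A$ this is at most $C_KA^{-1}\xi^{-d}r^{-(d-2+\eta)}=C_KA^{-\eta/2}\Phi_{\xi\sqrt A}(x)$. For $r\ge\sqrt A$ it is at most $C_KA^{1-(b-d)/2}\Phi_{\xi\sqrt A}(x)$, which is smaller.
\end{proof}

We turn to the proposition. Sum \eqref{flowhyp} over $x$, with weights $1$ and $|x|^2$. This gives $\partial_\gb\chi=\chi^2(1+O(\lambda))$ and $\partial_\gb(\chi\xi^2)=2\chi^2\xi^2(1+O(\lambda))$. Therefore
\begin{equation}\label{logder}
\partial_\gb\log\xi^2=(1+O(\lambda))\,\partial_\gb\log\chi,
\end{equation}
and \eqref{chixi} follows.

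Let $K_0=K_0(d,\eta,b)$ be such that $J\le K_0H_0$. Choose $A=A(K)\ge2$ with $C_K(A/2)^{-\eta/2}\le1$, where $C_K$ is the constant of Lemma \ref{geom}. From now on $\lambda$ is small in terms of $K$ and $A$.

Fix $\gb\le\gb_1$. Put $\gb'=0$ if $\chi(\gb)\le A$, and otherwise define $\gb'$ by $\chi(\gb')=\chi(\gb)/A$. Write
\[
\chi_1=\chi(\gb'),\qquad\xi_1=\xi(\gb'),\qquad A_1=\chi(\gb)/\chi_1,\qquad P=F_{\gb'}/\chi_1.
\]
Consider $f_u=F_{\gb'+u/\chi_1}/\chi_1$ for $0\le u\le u_1:=\chi_1(\gb-\gb')$. By \eqref{chixi}, $u_1=(1+O(\lambda))(1-1/A_1)$. Hence $\tilde A:=1/(1-u_1)$ lies in $[A_1/2,2A_1]$. By \eqref{logder}, the ratio $\xi(\gb)/(\xi_1\sqrt{\tilde A})$ lies in $[1/2,2]$.

We use the norm $\|f\|=\sup|f|/\Phi_{\xi_1}$, which satisfies $\|f*f'\|\le C\|f\|\,\|f'\|$ by \eqref{conv}. On $[\gb',\gb]$ we have $\xi_1\le\xi\le A\xi_1$, so \eqref{flowhyp} gives
\[
\|f_u\|\le C_{K,A},\qquad\|\partial_uf_u-f_u*f_u\|\le C_A\lambda.
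\]
The function $\tilde f_u=\sum_{k\ge1}u^{k-1}P^{*k}$ solves $\partial_u\tilde f=\tilde f*\tilde f$ with the same initial value. It satisfies $\tilde f_u\le\tilde f_{u_1}=\tilde AQ_{\tilde A}$, so $\|\tilde f_u\|\le C_{K,A}$ by Lemma \ref{geom}. Gronwall's lemma gives $\|f_{u_1}-\tilde f_{u_1}\|\le C_{K,A}\lambda$, and thus
\[
F_\gb/\chi(\gb)=f_{u_1}/A_1\le2Q_{\tilde A}+C_{K,A}\,\lambda\,\Phi_{\xi(\gb)}.
\]
If $\gb'=0$, then $P=J$ and Lemma \ref{geom} applies with the constant $K_0$. If $\gb'>0$, it applies with the constant $K$, and $\tilde A\ge A/2$. In both cases $Q_{\tilde A}\le C\Phi_{\xi(\gb)}$ with $C$ independent of $K$. For small $\lambda$ we conclude that $F\le C\chi\Phi_\xi$.

This bound and \eqref{flowhyp} give $\partial_\gb F\le C\chi^2\Phi_\xi*\Phi_\xi$. By \eqref{chixi} and \eqref{logder}, $\chi\le(\xi/L)^{2+\eta}$ and $\chi^2\,d\gb\le6\chi\,d\xi/\xi$. Using \eqref{conv},
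\[
F_\gb(x)\le J(x)+C\int_L^\infty\Big(\frac\xi L\Big)^{2+\eta}\xi^{-d}\min\Big\{\Big(\frac\xi{\br x}\Big)^{d-4+2\eta},\Big(\frac\xi{\br x}\Big)^b\Big\}\frac{d\xi}\xi\le C\Psi(x).
\]
Hence $F\le C_*H$, where we take $C_*\ge K_0$. \qed

\subsection{Proof of Proposition \ref{boot}}

Set $K=4C_*$, and fix $\lambda\le\lambda_1$ with $C_*\lambda\le\gep/4$. In Steps 1--3 we assume that $\kappa$ has finite range $R$. The thresholds $L_0$ and $\sigma_0$ will not depend on $R$, and Step 4 removes this assumption.

\medskip\noindent\emph{Step 1: a qualitative estimate.}
Suppose that $\|G_\gb(0,x)\|_p=O(|x|^{-b})$. We show that $\|G_{\gb'}(0,x)\|_p$ decays exponentially for some $\gb'>\gb$.

Let $S=\Lambda_r\setminus\Lambda_{r-L}$ and $S'=\Lambda_{r+R+L}\setminus\Lambda_{r+R}$. A path from $0$ to $x\notin\Lambda_{r+R}$ joins $0$ to $S$ inside $\Lambda_r$, and joins $S'$ to $x$ outside $\Lambda_{r+R}$. The environments in these two regions are independent, so
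\[
\|G_{\gb'}(0,x)\|_p\le\|G^{\Lambda_r}_{\gb'}(0,S)\|_p\,|S'|\,\max_{v\in S'}\|G_{\gb'}(v,x)\|_p.
\]
At $\gb'=\gb$, the factor in front of the maximum is $O(r^{2d-2-b})$. By continuity, it is at most $1/2$ for some $r$ and some $\gb'>\gb$. Iterating gives the exponential decay.

Let $\gb_*$ be the supremum of the $\gb\le2$ for which $\|G_\gb(0,x)\|_p=O(|x|^{-b})$. Then $\gb_*>0$, and $\|G_\gb(0,x)\|_p$ decays exponentially, locally uniformly on $[0,\gb_*)$. By \eqref{russo}, $g_\gb$ is locally Lipschitz there. As $G_\gb$ is bounded and monotone in $\gb$, it is continuous in $L^p$. It follows that
\[
M(\gb):=\sup_x\frac{\max\{F_\gb(x),\ \ind_{x\ne0}\|G_\gb(0,x)\|_p\}}{H_\gb(x)}
\]
is continuous on $[0,\gb_*)$. Also $M(0)\le C_*$.

\medskip\noindent\emph{Step 2: the averaged two-point function almost solves a Riccati equation.}
Assume $M\le K$ on $[0,\gb_1]$, and set $h=\ind_0+KH$. We write $\lesssim$ for inequalities up to a constant depending only on $d,\eta,b$, and $C_L$ for constants that may also depend on $L$.

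Since $J\le F\le KH$, we have $KH(0)\ge1/|\Lambda_L|$. So $h$ is $D$-regular with $D\le C_L$, and Proposition \ref{tails} applies. Also $\|J^\gp(u,v)-J(u-v)\|_p\le C\sigma J(u-v)$. Sum \eqref{russo} against $J^\gp(u,v)$, integrate in $\gb$, average, and let $\Lambda\uparrow\Z^d$. By \eqref{fluct} and H\"older's inequality (with at most six factors), we obtain, for small $\sigma$,
\begin{equation}\label{riccati}
|\partial_\gb g-g*J*g|\le C_L\sigma\,k+2\,h*(hk)*h,\qquad\text{where }k:=h*J*h.
\end{equation}
Here $hk$ is the pointwise product.

The function $H$ changes by a factor bounded independently of $L$ when its argument moves by a vector of $\Lambda_L$. With $J\le KH$, this gives
\[
J*h\lesssim H,\qquad H\lesssim J*H\lesssim H*H,\qquad H*h\lesssim H*H.
\]
In particular $k\lesssim H*H$ and $J*k\lesssim H*H$. Because $d\ge7$, Young's inequality yields
\[
\sup k\lesssim|\Psi|_2^2\lesssim L^{-d},\qquad\sup H*k\lesssim|\Psi|_{3/2}^3\lesssim L^{-d}.
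\]
Moreover, $H$ satisfies \eqref{3G} with constant $2^b$. Hence
\[
H*(hk)=k(0)H+K\,H*(Hk)\lesssim L^{-d}H.
\]
Convolving \eqref{riccati} with $J$, we find
\[
|\partial_\gb F-F*F|\lesssim(C_L\sigma+L^{-d})\,H*H.
\]
Choosing first $L$ large and then $\sigma$ small, we get \eqref{flowhyp} on $[0,\gb_1]$.

\medskip\noindent\emph{Step 3: the continuity argument.}
Under the assumption of Step 2, Proposition \ref{flow} gives $F\le C_*H$. For $x\ne0$, BK gives $G(0,x)\le\gb\sum_vJ^\gp(0,v)G(v,x)$, so that $g(x)\le2F(x)+C_L\sigma H(x)$. With \eqref{fluct}, and for small $\sigma$,
\[
\|G(0,x)\|_p\le(2C_*+C_L\sigma)H(x)\le3C_*H(x).
\]
Thus $M\le4C_*$ on $[0,\gb_1]$ implies $M\le3C_*$ there. By continuity, $M\le3C_*$ on $[0,\gb_*)$, and \eqref{envelope} and \eqref{chixi} hold on this interval.

As $\chi(0)=1$, \eqref{chixi} forces $\gb_*\le4/3$. If $\chi$ were bounded on $[0,\gb_*)$, then $\xi$ would be bounded too. Monotone convergence in \eqref{envelope} would give $\|G_{\gb_*}(0,x)\|_p=O(|x|^{-b})$, contradicting Step 1. So $1/\chi\to0$ as $\gb\uparrow\gb_*$, and $\gb_*=\gb_c$. Integrating \eqref{chixi} gives \eqref{exponents} and $\gb_c\in[4/5,4/3]$.

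\medskip\noindent\emph{Step 4: general covariances.}
The function $\kappa_R(x)=\kappa(x)\prod_{j=1}^d(1-|x_j|/R)_+$ is a symmetric covariance of finite range that satisfies \eqref{cov}. So the proposition holds for $\kappa_R$, uniformly in $R$. Take a subsequence along which the corresponding critical points converge, say to $\gb_\infty\in[4/5,4/3]$.

Fix $\gb<\gb_\infty$. By \eqref{envelope} and \eqref{exponents}, $\|G_\gb(0,x)\|_p=O(|x|^{-b})$ uniformly in large $R$. We also have
\[
0\le G(0,x)-G^\Lambda(0,x)\le G(0,\Lambda^c),
\]
and $G^\Lambda(0,x)$ is a bounded continuous function of finitely many coordinates of $\gp$. Therefore $g_\gb(x)$, $\|G_\gb(0,x)\|_p$, $\chi$ and $\xi$ converge to their values for $\kappa$. The bounds \eqref{envelope} and \eqref{exponents} pass to the limit, with $\gb_\infty$ in place of $\gb_c$. This also shows that $\gb_\infty=\gb_c$. \qed

\subsection{Proof of Proposition \ref{sharp}}

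The use of decision trees with a decomposition of the field follows Muirhead \cite{Muirhead}, and the use of marked vertices follows \cite{Hutchcroft2}. Let $\gb_0>0$ be such that $\theta(\gb_0)=0$. We show that $\chi(\gb)<\infty$ for all $\gb<\gb_0$. Constants may depend on the model and on $\gb_0$.

Set $m_n(\gb)=\bE_\gb[1-e^{-|\cC|/n}]$. We first prove that there are $c,c'>0$ such that, for $\gb'<\gb\le\gb_0$,
\begin{equation}\label{sprinkle}
m_n(\gb)\le m\le1/4\qquad\Longrightarrow\qquad\bP_{\gb'}(|\cC|\ge n)\le\exp\big(-c(\gb-\gb')m^{-c'}\big).
\end{equation}
Work in a finite box $\Lambda$, at a parameter in $[\gb',\gb]$. Mark each vertex independently with probability $1-e^{-1/n}$. Let $A$ be the event that the cluster of $0$ in $\Lambda$ has at least $n$ vertices, and $A'$ the event that it contains a mark. Then
\[
\mathrm{Cov}(\ind_A,\ind_{A'})\ge(1-e^{-1}-m)\bP(A)\ge\bP(A)/3.
\]
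By (D), these events depend on finitely many independent coordinates: the marks, one uniform variable $U_e$ for each edge, the vectors $W_z$, and the restriction of $\psi^R$ to $\Lambda$, counted as a single coordinate.

The OSSS inequality \cite{OSSS} bounds the covariance by $\sum_i\delta_i\,\mathrm{Inf}_i$. Here $\delta_i$ is the probability that a given decision tree for $A'$ reveals coordinate $i$, and $\mathrm{Inf}_i$ is the probability that resampling this coordinate changes $\ind_A$. Our tree reveals the marks and $\psi^R$, and then explores the clusters of all marked vertices. It reveals a given $U_e$ with probability at most $2m$, and a given $W_z$ with probability at most $CR^dm$.

Let $w_e$ be the rate of the edge $e$, and set $I_e=\bbE[w_ee^{-w_e}\,\bP^\gp(e\text{ is pivotal for }A)]$. By Russo's formula, $\sum_eI_e\le\gb_0\,\partial_\gb\bP(A)$. The marks have no influence on $A$, and $U_e$ has influence at most $2I_e$.

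For a Gaussian coordinate $Z$, join $Z$ to an independent copy $Z'$ by the path $Z\cos t+Z'\sin t$, $0\le t\le\pi/2$, keeping the $U_e$ fixed. At each time the velocity is independent of the position. Russo's formula along this path then bounds the influence of $Z$ by $C\sum_es_eI_e$, where $s_e$ is the standard deviation of the contribution of $Z$ to $\gp_u+\gp_v$, for $e=\{u,v\}$. Each edge is affected by at most $CR^d$ of the $W_z$. Altogether, with $c$ from (D),
\[
\bP(A)\le C\,(R^{2d}m+R^{-c/2})\,\partial_\gb\bP(A).
\]
Take $R=\lceil m^{-1/(4d)}\rceil$, integrate, and let $\Lambda\uparrow\Z^d$. This gives \eqref{sprinkle}.

As $\theta(\gb_0)=0$, for every small $u_0>0$ there is $n_0$ with $m_{n_0}(\gb_0)\le u_0$. Define
\[
u_{j+1}=u_j^2,\qquad n_{j+1}=\lceil2n_j/u_j^2\rceil,\qquad\gb_{j+1}=\gb_j-u_j^{c'/2}.
\]
If $m_{n_j}(\gb_j)\le u_j$, then \eqref{sprinkle} gives
\[
\bP_{\gb_{j+1}}(|\cC|\ge n_j)\le\exp(-cu_j^{-c'/2})\le u_j^2/2.
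\]
Hence $m_{n_{j+1}}(\gb_{j+1})\le n_j/n_{j+1}+u_j^2/2\le u_{j+1}$, and these bounds hold for every $j$ by induction. Since $n_{j+1}\le Cn_0u_j^{-6}$, we obtain
\[
\chi\big(\lim_j\gb_j\big)\le n_0+\sum_{j\ge0}n_{j+1}\exp(-cu_j^{-c'/2})<\infty.
\]
Finally, $\lim_j\gb_j\to\gb_0$ as $u_0\to0$. \qed

\begin{thebibliography}{99}

\bibitem{AN} M. Aizenman and C. M. Newman, \emph{Tree graph inequalities and critical behavior in percolation models}, J. Stat. Phys. 36 (1984).

\bibitem{Alexander} K. S. Alexander, \emph{The effect of disorder on polymer depinning transitions}, Commun. Math. Phys. 279 (2008).

\bibitem{BA} D. J. Barsky and M. Aizenman, \emph{Percolation critical exponents under the triangle condition}, Ann. Probab. 19 (1991).

\bibitem{Berger} Q. Berger, \emph{Comments on the influence of disorder for pinning model in correlated Gaussian environment}, ALEA 10 (2013).

\bibitem{BR} A. Blanc-Renaudie, \emph{Markovian renormalisation for percolation in high-dimension: semi-decidability of mean field behavior}, arXiv:2609.20764.

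\bibitem{Borell} C. Borell, \emph{The Brunn--Minkowski inequality in Gauss space}, Invent. Math. 30 (1975).

\bibitem{CD} Z. Cai and J. Ding, \emph{One-arm exponent of critical level-set for metric graph Gaussian free field in high dimensions}, Probab. Theory Relat. Fields (2025).

\bibitem{CCFS} J. T. Chayes, L. Chayes, D. S. Fisher and T. Spencer, \emph{Finite-size scaling and correlation lengths for disordered systems}, Phys. Rev. Lett. 57 (1986).

\bibitem{DM} V. Dewan and S. Muirhead, \emph{Upper bounds on the one-arm exponent for dependent percolation models}, Probab. Theory Relat. Fields 185 (2023).

\bibitem{DPR} A. Drewitz, A. Pr\'evost and P.-F. Rodriguez, \emph{Critical exponents for a percolation model on transient graphs}, Invent. Math. 232 (2023).

\bibitem{DGRS} H. Duminil-Copin, S. Goswami, P.-F. Rodriguez and F. Severo, \emph{Equality of critical parameters for percolation of Gaussian free field level sets}, Duke Math. J. 172 (2023).

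\bibitem{DMPS} H. Duminil-Copin, A. Markar, R. Panis and G. Slade, \emph{A random walk approach to high-dimensional critical phenomena}, arXiv:2605.21438.

\bibitem{HS} T. Hara and G. Slade, \emph{Mean-field critical behaviour for percolation in high dimensions}, Commun. Math. Phys. 128 (1990).

\bibitem{Harris} A. B. Harris, \emph{Effect of random defects on the critical behaviour of Ising models}, J. Phys. C 7 (1974).

\bibitem{Hutchcroft2} T. Hutchcroft, \emph{New critical exponent inequalities for percolation and the random cluster model}, Probab. Math. Phys. 1 (2020).

\bibitem{Hutchcroft} T. Hutchcroft, \emph{On the derivation of mean-field percolation critical exponents from the triangle condition}, J. Stat. Phys. 189 (2022).

\bibitem{Lacoin} H. Lacoin, \emph{The martingale approach to disorder irrelevance for pinning models}, Electron. Commun. Probab. 15 (2010).

\bibitem{Muirhead} S. Muirhead, \emph{Sharpness of the phase transition for level-set percolation of long-range correlated Gaussian fields}, arXiv preprint (2022).

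\bibitem{OSSS} R. O'Donnell, M. Saks, O. Schramm and R. A. Servedio, \emph{Every decision tree has an influential variable}, Proc. 46th IEEE FOCS (2005).

\bibitem{Pisier} G. Pisier, \emph{Probabilistic methods in the geometry of Banach spaces}, Lecture Notes in Math. 1206, Springer (1986).

\bibitem{SWW} J. Song, M. Wang and R. Wei, \emph{Scaling limit for the pinning model in correlated Gaussian environment beyond the $L^2$-regime}, arXiv:2609.03607.

\bibitem{Toninelli} F. L. Toninelli, \emph{A replica-coupling approach to disordered pinning models}, Commun. Math. Phys. 280 (2008).

\bibitem{Weinrib} A. Weinrib, \emph{Long-range correlated percolation}, Phys. Rev. B 29 (1984).

\bibitem{WH} A. Weinrib and B. I. Halperin, \emph{Critical phenomena in systems with long-range-correlated quenched disorder}, Phys. Rev. B 27 (1983).

\end{thebibliography}

\end{document}
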